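\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\Gal}{\mathrm{Gal}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

{\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
}

\begin{document}

\baselineskip=17pt

\title[Specializations of irreducible polynomials]{Specializations of irreducible polynomials: polynomial bounds in Hilbert's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Hilbert's irreducibility theorem holds with bounds that are polynomial in the degree. If $P(T,Y)\in\Zz[T,Y]$ is irreducible in $\Qq(T)[Y]$, of degree $d\geq 2$ and height $H$, then $P(t,Y)$ is irreducible for some positive integer $t\ll d^6(\log H+d\log d)^2$. This answers a question listed by Waldschmidt and studied by D\`ebes and Walkowiak; the earlier general bounds were exponential in $d$. We also bound the number of exceptional specializations, over any number field and in any number of variables. Similar bounds hold for the preservation of primitivity and of symmetric and alternating Galois groups, but not for the preservation of an arbitrary Galois group.
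\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $K\subset\Cc$ be a number field of degree $\kappa$ and $\OK$ its ring of integers. The {\it height} $H(F)$ of a non-zero polynomial $F$ over $\OK$ is the largest modulus of a conjugate of one of its coefficients. Given $P(T,Y)\in\OK[T,Y]$, irreducible in $K(T)[Y]$ and of degree $n$ in $Y$, call $t\in\Zz$ {\it good} if $P(t,Y)$ is irreducible of degree $n$ in $K[Y]$, and {\it bad} otherwise. Hilbert's irreducibility theorem asserts that good integers exist.

The problem considered here is how far one has to go to find one. For $K=\Qq$, is the least good positive integer bounded by a polynomial in $\deg(P)$ and $\log H(P)$? This question is the subject of the paper \cite{DW} of D\`ebes and Walkowiak. A polynomial bound in the degree and the height is also asked for in Waldschmidt's list of open problems \cite[3.26]{Wa}. For indecomposability in place of irreducibility, Bodin, Ch\`eze and D\`ebes \cite{BCD} proved a Hilbert like theorem in which the exceptions lie on a hypersurface of polynomially bounded degree, so that a random specialization of polynomial size succeeds. The bad integers of Hilbert's theorem can be Zariski dense, and no argument of that kind applies to them.

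Effective forms of Hilbert's theorem were given by Cohen \cite{Co}, D\`ebes \cite{De2}, Schinzel and Zannier \cite{SZ} and Walkowiak \cite{Wal}, who obtained a polynomial dependence on $\log H(P)$. For $K=\Qq$ and $m=\deg_T P$, Paredes and Sasyk \cite[theorem 1.1]{PS} show that the number of bad integers in $[-B,B]$ is\footnote{The constant implied by $\ll$ is always absolute.}
$$\ll 2^{25n}\,n^{26}\,m^{21}\,(1+\log H(P))^6\,B^{1/2}.$$
To our knowledge all previous general bounds are at least exponential in $n$. The usual reduction attaches a curve to each of the $2^n$ sets of roots that could form a factor, and these curves may have exponentially large degree. The bound of \cite{DW} is polynomial when a certain invariant of the Galois group, the Hilbert index, stays bounded. Our first result removes the exponential for all polynomials.

\begin{theorem} \label{th:count}
Let $P\in\OK[T,Y]$ be irreducible in $K(T)[Y]$, with $\deg_YP=n\geq2$, $\deg_TP\leq m$ {\rm (}$m\geq1${\rm )} and $H(P)\leq H$. For every $B\geq1$, the number of bad integers in $[-B,B]$ is at most
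$$1500\; m^{1/2}\,(\kappa n)^{5/2}\,B^{1/2}\,\log\big((m+1)(n+1)HB^m\big).$$
\end{theorem}

The question above therefore has a positive answer, even for several polynomials at once and uniformly in the number field.

\begin{corollary} \label{cor:least}
Let $P_1,\ldots,P_N\in\OK[T,Y]$ be irreducible in $K(T)[Y]$, of degree $\leq m$ in $T$ {\rm (}$m\geq1${\rm )}, of degree between $2$ and $n$ in $Y$ and of height $\leq H$. Then some positive integer
$$t\ll N^2\,m\,(\kappa n)^5\,\big(\log H+m\log(\kappa mnN)\big)^2$$
is good for all of them.
\end{corollary}

The polynomial $Y^2-T$ shows that the exponent of $B$ in theorem \ref{th:count} is best possible. For $K=\Qq$ the factor $\log B$ can be removed at the cost of larger exponents (corollary \ref{cor:nolog}). The least good positive integer can exceed $m(n+1)$ (\S\ref{sssec:examples}, example (a)).

We turn next to tuples of indeterminates $\underline T=(T_1,\ldots,T_r)$ and $\underline Y=(Y_1,\ldots,Y_s)$. In this generality the estimate of Cluckers, D\`ebes, Hendel, Nguyen and Vermeulen \cite[theorem 1.10]{CDHNV} for a polynomial of degree $d$ contains a factor $2^{c(r)(d+1)^s}$. The following bound is polynomial in the degree and in the number of variables. It is the counterpart for irreducibility of the probabilistic statement that closes \cite{BCD}.

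\begin{theorem} \label{th:several}
Let $F\in\OK[\underline T,\underline Y]$ be irreducible in $K[\underline T,\underline Y]$, of total degree $d\geq2$, with $\deg_{\underline Y}F\geq1$. Set $\nu=r+s$. For $\underline t$ chosen uniformly in $\{1,\ldots,B\}^r$, the probability that $F(\underline t,\underline Y)$ is not irreducible in $K[\underline Y]$ is
$$\ll \kappa^{5/2}\,\nu\,d^6\,\big(\log H(F)+d\log(\nu dB)\big)\,B^{-1/2}.$$
\end{theorem}

Both theorems come from a statement about Galois groups. Let
$$P=a_0(T)Y^n+\cdots+a_n(T)\in\OK[T,Y]$$
be {\it separable}, that is, assume that its discriminant $\Delta(T)$ relative to $Y$ is non-zero; $P$ may be reducible. Let $n$, $m$, $H$, $B$ be as in theorem \ref{th:count} and set
$$\Lambda=(m+1)(n+1)HB^m,\qquad \mathcal E=1500\;\kappa^{5/2}\,m^{1/2}\,n^{3/2}\,B^{1/2}\log\Lambda .$$
Let $G$ be the Galois group of $P$ over $K(T)$. Call $t\in\Zz$ {\it regular} if $a_0(t)\Delta(t)\neq0$. The Galois group $G_t$ of $P(t,Y)$ over $K$ is then a subgroup of $G$, defined up to conjugation.

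\begin{theorem} \label{th:main}
Let $V\neq0$ be a finite dimensional representation of $G$ over $\Qq$. With at most $\mathcal E\dim V$ exceptions, every integer $t\in[-B,B]$ is regular and such that $G_t$ and $G$ have the same fixed vectors in $V$.
\end{theorem}

\begin{corollary} \label{cor:galois}
With the same notation, the integers $t\in[-B,B]$ are regular and have the following properties.
\vskip 1mm

\noindent
{\rm (a)} For $k\geq1$, the groups $G_t$ and $G$ have the same orbits on $k$-tuples of roots, with at most $n^k\mathcal E$ exceptions.
\vskip 1mm

\noindent
{\rm (b)} If $G$ is primitive then so is $G_t$, with at most $n^2\mathcal E$ exceptions.
\vskip 1mm

\noindent
{\rm (c)} If $G$ is $S_n$ or $A_n$ then $G_t=G$, with at most $n^6\mathcal E$ exceptions.
\end{corollary}

Assertion (c) is the only result of the paper that uses the classification of finite simple groups. Some hypothesis on $G$ is needed in it: for general separable $P$, the least positive $t$ with $G_t=G$ has no polynomial bound (\S\ref{sssec:examples}, example (b)).

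Here is the idea of the proof, for $K=\Qq$ and $P$ monic with real roots $y_1(T),\ldots,y_n(T)$ on a short interval. We find $f\in\Zz[T,Y]$ and $u_1,\ldots,u_n\in\Zz[T]$ such that the $n$ functions $u_i(T)+f(T,y_i(T))$ are very small on the interval. This is possible because $u_i$ may depend on the root, which gives about twice as many unknown polynomials as functions. If a set $S$ of roots forms a factor of $P(t,Y)$, the sum of these functions over $S$ has a rational Taylor series at $t$, and being small it vanishes there to high order. The $2^n$ sums lie in one space of dimension at most $2n$, so a single Wronskian detects all the bad integers of the interval.

The individual tools are classical. Auxiliary functions and Eisenstein's theorem were applied to Hilbert's theorem by Sprind\v zuk \cite{Sp} and D\`ebes \cite{De1}. The division into short intervals is as in Bombieri and Pila \cite{BP}, the degree of the auxiliary function tends to infinity as in the Schneider--Lang method, and the count of zeros of the Wronskian is a form of Fuchs' relation. What appears to be new is the use of the polynomials $u_i$ to treat all sets of roots with one construction.

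\section{Preliminaries and first results}

In \S\S\ref{ssec:groups}--\ref{ssec:zero}, $P$ is a separable polynomial as in theorem \ref{th:main}.

\subsection{Specialized Galois groups} \label{ssec:groups}

Let $\sigma$ range over the embeddings $K\rightarrow\Cc$. Denote by $\Sigma\subset\Cc$ the set of all roots of the polynomials $(a_0\Delta)^\sigma$. Then $|\Sigma|\leq2\kappa mn$, and an integer is regular if and only if it is not in $\Sigma$.

Inside an algebraic closure of $\Cc(T)$, let $L$ be the field generated over $\Qq(T)$ by the fields $\sigma(K)$ and the roots of the polynomials $P^\sigma$. It is a finite Galois extension of $\Qq(T)$; set $\Gamma=\Gal(L/\Qq(T))$. Let $\mathcal A\subset L$ be the ring generated by $T$, the rings $\sigma(\OK)$ and the elements $a_0^\sigma\,y$ with $y$ a root of $P^\sigma$. This ring is stable under $\Gamma$ and integral over $\Zz[T]$. Every element of $L$ falls in $\mathcal A$ after multiplication by a suitable non-zero element of $\Zz[T]$.

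Let $\Dd$ be an open disc with real center, disjoint from $\Sigma$. Each $P^\sigma$ has $n$ holomorphic roots on $\Dd$. So we can fix an embedding of $L$ in the field of meromorphic functions on $\Dd$ that is the identity on $T$ and on constants. The elements of $\mathcal A$ are then holomorphic on $\Dd$.

For an integer $t\in\Dd$, expansion at $t$ embeds $L$ in $\Qb((T-t))$. The action of $\Gal(\Qb/\Qq)$ on coefficients preserves $L$, since $L/\Qq(T)$ is normal. Let $\Gamma_t\subset\Gamma$ be the resulting subgroup. Up to conjugation it depends neither on $\Dd$ nor on the embedding. We note two properties.
\smallskip

\noindent
{\rm (i)} An element of $L$ fixed by $\Gamma_t$ has an expansion at $t$ with rational coefficients.

\noindent
{\rm (ii)} Complex conjugation induces the element $\tau\in\Gamma$ given by $(\tau f)(x)=\overline{f(\overline x)}$. This one element lies in $\Gamma_t$ for all integers $t\in\Dd$.
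\smallskip

The group $\Gamma'=\Gal(L/K(T))$ has index $\kappa$ in $\Gamma$ and surjects onto $G$. Superscripts will denote spaces of fixed vectors.

\begin{lemma} \label{lem:induction}
Let $V$ be a representation of $G$ over $\Qq$, viewed as a representation of $\Gamma'$, and let $\widetilde V$ be the induced representation of $\Gamma$. Then $\dim\widetilde V=\kappa\dim V$, $\widetilde V^{\Gamma}\simeq V^G$, and $\widetilde V^{\Gamma_t}\simeq V^{G_t}$ for every regular $t$.
\end{lemma}

\begin{proof}
The first isomorphism is Frobenius reciprocity. The group $\Gamma_t\cap\Gamma'$ is the image of $\Gal(\Qb/K)$. It permutes the roots of $P$ as it permutes their values at $t$, which are the distinct roots of $P(t,Y)$; so its image in $G$ is $G_t$. Every embedding of $K$ extends to an automorphism of $\Qb$, so $\Gamma=\Gamma_t\Gamma'$. Hence the restriction of $\widetilde V$ to $\Gamma_t$ is induced from the representation $V$ of $\Gamma_t\cap\Gamma'$, and Frobenius reciprocity gives the second isomorphism.
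\end{proof}

\subsection{Estimates for the denominators}

We need an explicit form of Eisenstein's theorem.

\begin{lemma} \label{lem:eisenstein}
Let $t\in\Dd$ be an integer and $q_t=|N_{K/\Qq}\Delta(t)|$. For every $f\in\mathcal A$, the coefficients of the power series $f(t+q_tX)$ are algebraic integers. If $|t|\leq B$ then $1\leq q_t\leq\Lambda^{2\kappa n}$.
\end{lemma}

\begin{proof}
It is enough to treat $f=a_0^\sigma\,y$ with $y$ a root of $P^\sigma$; we drop $\sigma$ from the notation. Let $\mathcal O\subset\Qb$ be the valuation ring of a finite place. We show that $f(t+q_tX)\in\mathcal O[[X]]$.

Suppose first that $y_0=y(t)$ is in $\mathcal O$. Write $P(t,Y)=(Y-y_0)P_1(Y)$ with $P_1\in\mathcal O[Y]$ and set $\eta=P_1(y_0)=\partial_YP(t,y_0)\neq0$. As $\Delta(t)=\eta^2\,\mathrm{disc}(P_1)$, the element $\eta^2$ divides $q_t$ in $\mathcal O$. By Taylor's formula,
$$\eta^{-2}P(t+\eta^2X,\;y_0+\eta Z)-Z$$
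lies in the ideal $(X,Z^2)$ of $\mathcal O[X,Z]$. Solving $P(t+\eta^2X,y_0+\eta Z)=0$ for $Z\in X\Qb[[X]]$ coefficient by coefficient, we get $Z\in\mathcal O[[X]]$. Thus $y(t+\eta^2X)$ is in $\mathcal O[[X]]$, and so are $y(t+q_tX)$ and $f(t+q_tX)$.

If $y_0\notin\mathcal O$ then $1/y_0\in\mathcal O$. The reciprocal polynomial $Y^nP(T,1/Y)$ has the root $1/y$ and the same discriminant $\Delta$, provided discriminants are taken in the formal degrees $n$ and $n-1$. The identity $\Delta(t)=\eta^2\,\mathrm{disc}(P_1)$ remains valid with this convention. So $(1/y)(t+q_tX)\in\mathcal O[[X]]$, and we conclude from
$$a_0\,y=-(a_1+a_2\,y^{-1}+\cdots+a_n\,y^{1-n}).$$

Finally, the discriminant of a complex polynomial of degree $n$ has modulus at most $n^n$ times the power $2n-2$ of its Euclidean norm \cite{Ma}. Hence $|\Delta^\sigma(t)|\leq n^n(n+1)^{n-1}((m+1)HB^m)^{2n-2}\leq\Lambda^{2n}$ for each $\sigma$.
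\end{proof}

\subsection{A zero estimate} \label{ssec:zero}

Say that an element of $L$ has {\it growth at most $\lambda$} if all its branches are $O(|T|^\lambda)$ at infinity. Every element of $L$ has finite growth.

\begin{lemma} \label{lem:zero}
Let $M$ be a $\Gamma$-stable $\Qq$-subspace of $\Qq\mathcal A$, of dimension at most $\mu$, whose elements have growth at most $\lambda\geq0$. Let $\mathcal T\subset\Dd$ be a finite set such that each $t\in\mathcal T$ is a zero of order $\geq J$ of some non-zero element of $M$. Then
$$|\mathcal T|\,(J-\mu+1)\leq\mu\lambda+\mu^2|\Sigma| .$$
\end{lemma}

\begin{proof}
We may assume $M\neq0$. Let $\psi_1,\ldots,\psi_k\in M$ be a basis of the complex space $M_\Cc$ of functions on $\Dd$ spanned by $M$. Then $k\leq\mu$, and the Wronskian $\mathcal W=\det(\psi_i^{(j-1)})_{1\leq i,j\leq k}$ is not identically zero. A change of basis multiplies it by a non-zero constant. Using a basis that contains a function of order $\geq J$ at $t$, we see that $\mathcal W$ has order at least $J-k+1$ at each $t\in\mathcal T$.

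The $\psi_i$ continue analytically along all paths in $\Cc\setminus\Sigma$. Continuation along a loop fixes $T$ and the constants and permutes the roots of each $P^\sigma$, so it acts on $L$ as an element of $\Gamma$. It therefore induces a linear automorphism of $M_\Cc$ of order dividing $|\Gamma|$, and multiplies $\mathcal W$ by the determinant of this automorphism. Thus $\mathcal W^{|\Gamma|}$ is single valued and holomorphic on $\Cc\setminus\Sigma$.

At a point of $\Sigma$ the Puiseux series of the $\psi_i$ have exponents $\geq0$, by integrality. Those of $\mathcal W$ then have exponents $\geq-k(k-1)/2$. At infinity the series of the $\psi_i$ and of their derivatives only involve powers of $T$ with exponent $\leq\lambda$, so $\mathcal W$ has growth at most $k\lambda$. Consequently $\mathcal W^{|\Gamma|}$ is a rational function with at most $|\Gamma|(k\lambda+k^2|\Sigma|)$ poles, counted with multiplicity and including infinity. It has as many zeros as poles, whence the result.
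\end{proof}

\subsection{Consequences of theorem \ref{th:main}}

\subsubsection{Proof of theorem \ref{th:count} and of the corollaries}
In the permutation representation attached to a finite $G$-set, the vectors fixed by a subgroup are the functions that are constant on its orbits. Theorem \ref{th:main} for the set of $k$-tuples of roots thus gives corollary \ref{cor:galois} (a). The case $k=1$, with $G$ transitive, is theorem \ref{th:count}.

An invariant equivalence relation is a union of orbits on pairs, and transitivity means that the diagonal is one orbit. So (b) follows from the case $k=2$.

For (c) with $n\leq7$, use the regular representation, of dimension $\leq n!\leq n^6$. For $n\geq8$ use the sum of the sign character and the permutation representation on $6$-tuples of distinct roots; its dimension is $\leq n^6$. If $t$ is not exceptional then $G_t$ is $6$-transitive, so it contains $A_n$ by the classification of finite simple groups \cite[\S7.3]{DM}. It is contained in $A_n$ only if $G$ is. Hence $G_t=G$.

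For corollary \ref{cor:least}, set $A=N^2m(\kappa n)^5$, $h=\log H+m\log(\kappa mnN)$ and $B=\lceil\gamma Ah^2\rceil$ with $\gamma\geq2$. We have $m\ll h$, $m\log A\leq5h$ and $m\log h\leq m\log m+h\leq2h$. Therefore $\log\Lambda\ll h\log\gamma$. By theorem \ref{th:count}, the number of integers in $[1,B]$ that are bad for some $P_i$ is
$$\ll A^{1/2}B^{1/2}h\log\gamma\leq B\,\gamma^{-1/2}\log\gamma .$$
This number is less than $B$ when $\gamma$ is a large absolute constant.

\subsubsection{Examples} \label{sssec:examples}

(a) Let $m\geq1$, $n\geq2$ and
$$P=\sum_{j=0}^n\lambda_j\prod_{k=1}^m(T-jm-k)\prod_{\substack{0\leq i\leq n\\ i\neq j}}(Y-i).$$
As a linear form in the $\lambda_j$ with coprime coefficients, this polynomial is irreducible. By Hilbert's theorem it is irreducible in $\Qq[T,Y]$ for some positive integer values of the $\lambda_j$, and its degrees are then $m$ and $n$. For integers $t$ with $jm<t\leq(j+1)m$ we have $P(t,j)=0$. So:
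\smallskip

\noindent
{\it all the integers $1,\ldots,m(n+1)$ can be bad.}
\medskip

\noindent
(b) Let $x$ be a large integer, $k=\lfloor\log x/(3\log\log x)\rfloor$ and $X=x^k$. The set $\mathcal N\subset[1,X]$ of products of $k$ distinct primes $\leq x$ satisfies
$$|\mathcal N|=\binom{\pi(x)}{k}\geq\Big(\frac{x}{2k\log x}\Big)^k\geq X(\log x)^{-2k}\geq Xx^{-2/3}.$$
Pick $x$ integers $a$ independently and uniformly in $(-X,X]$. For a given integer $t\in[1,X]$, the probability that no $t+a$ is in $\mathcal N$ is at most $\exp(-x^{1/3}/2)<1/X$. So there is a set $\mathcal S$ of at most $x$ integers in $(-X,X]$ such that $t+\mathcal S$ meets $\mathcal N$ for all these $t$. Set
$$P=\prod_{p\leq x\ \mathrm{prime}}(Y^2-p)\ \prod_{a\in\mathcal S}(Y^2-T-a).$$
This polynomial is separable, with $\deg P\leq4x$ and $\log H(P)\ll x(\log x)^2$. Its Galois group over $\Qq(T)$ has order $2^{\pi(x)+|\mathcal S|}$, by Kummer theory. For $1\leq t\leq X$ some $t+a$ is a product of primes $\leq x$, so the Galois group of $P(t,Y)$ is smaller. Since $k$ tends to infinity with $x$, we obtain:
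\smallskip

\noindent
{\it for separable $P$, the least positive integer preserving the Galois group is not bounded by any polynomial in $\deg P$ and $\log H(P)$.}
\medskip

\noindent
(c) Let $f(Y)\in\Zz[Y]$ be of degree $d\geq2$ and indecomposable in $\Qq[Y]$. By L\"uroth's theorem the Galois group of $f(Y)-T$ over $\Qq(T)$ is primitive. Corollary \ref{cor:galois} (b) with $m=1$ gives:
\smallskip

\noindent
{\it for some positive integer $t\ll d^7\log^2(d\,H(f))$, a root of $f(Y)-t$ generates a number field of degree $d$ with no subfield other than $\Qq$ and itself.}

\section{Proof of theorem \ref{th:main}} \label{sec:main}

There are two stages, of which the first is the main one. The notation is that of \S\ref{ssec:groups}.

\subsection{Stage 1: short intervals}

\begin{proposition} \label{prop:short}
Let $W$ be a non-trivial irreducible representation of $\Gamma$ over $\Qq$. Let $\Dd$ be an open disc disjoint from $\Sigma$, with center $t_0\in\Zz$ and radius $R\geq1$. Let $Q\geq2$ and let $\mathcal T$ be a set of integers $t$ such that
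$$|t-t_0|\leq\sqrt R/21,\qquad q_t\leq Q,\qquad W^{\Gamma_t}\neq0 .$$
Then $|\mathcal T|\leq2\dim W\cdot\log Q$.
\end{proposition}

\begin{proof}
If $\sqrt R<21$ then $|\mathcal T|\leq1<2\log2$. So assume that $\sqrt R\geq21$ and $\mathcal T\neq\emptyset$. Set
$$\rho=R/2,\qquad\rho_0=e^{-2}\sqrt\rho,\qquad\ell=\log\rho,\qquad\theta=\log(\rho/\rho_0)=\ell/2+2 .$$
Then $\ell>1$. As $e^2\sqrt2<21/2$, we have $\rho_0\geq2\sqrt R/21\geq\sqrt R/21+1$. So the closed unit discs centered at the points of $\mathcal T$ lie in the disc $|T-t_0|\leq\rho_0$.

\smallskip

\emph{The fixed data.} Let $U\subset W$ be the subspace fixed by $\tau$. By (ii) it contains $W^{\Gamma_t}$ for every $t\in\mathcal T$; in particular $w=\dim U\geq1$. Choose a basis $v_1,\ldots,v_w$ of $U$. For each $t\in\mathcal T$ choose
$$0\neq\xi_t\in W^{\Gamma_t}\cap(\Zz v_1+\cdots+\Zz v_w).$$

By the normal basis theorem, $L$ is the regular representation of $\Gamma$ over $\Qq(T)$. Hence the $\Gamma$-equivariant $\Qq$-linear maps $W\rightarrow L$ form a $\Qq(T)$-vector space of dimension $\dim W\geq w$. Choose linearly independent elements $f_1,\ldots,f_w$ of this space. After multiplying them by a non-zero element of $\Zz[T]$, we may assume that all the $f_j(v_i)$ are in $\mathcal A$. These functions are holomorphic on $\Dd$. They are fixed by $\tau$, so their Taylor coefficients at $t_0$ are real.

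Now let $D$ be an integer tending to infinity. In the rest of the proof, the constant $C$ and the constants in $O(\cdot)$ may depend on everything chosen so far, but not on $D$.

\smallskip

\emph{The auxiliary functions.} Let $\mathcal P$ be the set of polynomials $\sum_{k=0}^Dx_k(T-t_0)^k$ with $x_k\in\Zz$ and $0\leq x_k\leq\rho^{D-k}$. It has at least $\rho^{D(D+1)/2}$ elements, so
\begin{equation} \label{eq:points}
|\mathcal P^{2w}|\geq\exp(w\ell D^2).
\end{equation}
To $(u_1,\ldots,u_w,p_1,\ldots,p_w)\in\mathcal P^{2w}$ attach the functions
\begin{equation} \label{eq:phi}
\varphi_i=u_i+\sum_{j=1}^wp_j\,f_j(v_i)=\sum_{k\geq0}c_{i,k}(T-t_0)^k\qquad(i=1,\ldots,w).
\end{equation}
The $c_{i,k}$ are real. On the disc $|T-t_0|\leq\rho$ we have $|\varphi_i|\leq CD\rho^D$, and Cauchy's inequalities give
\begin{equation} \label{eq:cauchy}
|c_{i,k}|\,\rho_0^k\leq CD\,e^{\ell D-\theta k}\qquad(k\geq0).
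\end{equation}
Set $k_0=\lfloor(\ell+1)D/\theta\rfloor$. For $0\leq k\leq k_0$, the range of $c_{i,k}\,\rho_0^k$ allowed by (\ref{eq:cauchy}) can be cut into at most $2e^{(\ell+1)D-\theta k}$ intervals of length $\leq2CDe^{-D}$. So the vector $(c_{i,k}\,\rho_0^k)_{i\leq w,\,k\leq k_0}$ lies in one of at most
$$\prod_{k=0}^{k_0}\big(2e^{(\ell+1)D-\theta k}\big)^w=\exp\Big(w\,\frac{(\ell+1)^2}{\ell+4}\,D^2+O(D)\Big)$$
boxes. Since $(\ell+1)^2<\ell(\ell+4)$, comparison with (\ref{eq:points}) shows that for large $D$ two distinct elements of $\mathcal P^{2w}$ fall in the same box.

From now on $(u_1,\ldots,u_w,p_1,\ldots,p_w)$ denotes their difference. It is a non-zero tuple of polynomials in $\Zz[T]$ of degree $\leq D$. The corresponding functions (\ref{eq:phi}) satisfy
$$|c_{i,k}|\,\rho_0^k\leq
\begin{cases}
2CDe^{-D}&\text{if }k\leq k_0,\\
2CDe^{-D}e^{-\theta(k-k_0-1)}&\text{if }k>k_0,
\end{cases}$$
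the second case coming from (\ref{eq:cauchy}). Summing over $k$ yields
\begin{equation} \label{eq:small}
\max_{|T-t_0|\leq\rho_0}|\varphi_i|=O(D^2e^{-D})\qquad(i=1,\ldots,w).
\end{equation}

Set $f=\sum_jp_jf_j$, an equivariant map $W\rightarrow L$. Let $u:U\rightarrow\Qq[T]$ be the linear map with $u(v_i)=u_i$. For $v\in U$ set $\varphi(v)=u(v)+f(v)$, so that $\varphi(v_i)=\varphi_i$.

\smallskip

\emph{Non-vanishing.} For large $D$ we have $f\neq0$. Indeed, otherwise all the $p_j$ are zero and $\varphi_i=u_i$. The $c_{i,k}$ are then integers of modulus $<1$, since $\rho_0\geq1$. So all the $u_i$ are zero as well, which is excluded.

As $W$ is irreducible, $f$ is injective. If $\varphi(v)=0$, then $f(v)=-u(v)\in\Qq[T]$ is fixed by $\Gamma$, and so $v\in W^\Gamma=0$. Thus $\varphi(\xi_t)\neq0$ for every $t\in\mathcal T$.

\smallskip

\emph{Zeros of high order.} Let $t\in\mathcal T$ and write $\varphi(\xi_t)=\sum_kb_k(T-t)^k$. This function is in $\mathcal A$ and is fixed by $\Gamma_t$. By (i) and lemma \ref{lem:eisenstein}, $q_t^kb_k\in\Zz$ for all $k$. On the other hand, $\varphi(\xi_t)$ is a linear combination of the $\varphi_i$ with coefficients independent of $D$. So (\ref{eq:small}) and Cauchy's inequalities on the unit disc centered at $t$ give $b_k=O(D^2e^{-D})$, uniformly in $k$. Hence $|q_t^kb_k|=O(Q^kD^2e^{-D})$. It follows that $b_k=0$ for all $k<J$, for some integer
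$$J=\frac{D}{\log Q}-O(\log D)$$
which can be taken the same for all $t\in\mathcal T$.

\smallskip

\emph{Conclusion.} The space $M=u(U)+f(W)$ is stable under $\Gamma$ and has dimension at most $\mu=2\dim W$. It is contained in $\Qq\mathcal A$, because the conjugates of $v_1$ span $W$. Its elements have growth at most $D+O(1)$, and it contains all the functions $\varphi(\xi_t)$. Lemma \ref{lem:zero} gives
$$|\mathcal T|\,\Big(\frac{D}{\log Q}-O(\log D)\Big)\leq2\dim W\cdot D+O(1).$$
Divide by $D$ and let $D$ tend to infinity.
\end{proof}

\subsection{Stage 2: from short intervals to $[-B,B]$}

Let $\mathcal X$ be the set of integers $t\in[-B,B]$ that are not regular or satisfy $V^{G_t}\neq V^G$. Set
$$b=2\kappa mn,\qquad Q=\Lambda^{2\kappa n},\qquad N_0=2\kappa\dim V\cdot\log Q\geq1 .$$
We show that $|\mathcal X|\leq255\,N_0\sqrt{bB}$. As $255\cdot4\sqrt2<1500$, this proves theorem \ref{th:main}. If $B<b$ the inequality is clear, because $2B+1\leq3\sqrt{bB}$. So assume $B\geq b$.

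Let $\delta(t)$ be the distance from $t$ to $\Sigma$ (infinite if $\Sigma$ is empty). Write the representation $\widetilde V$ of lemma \ref{lem:induction} as a direct sum of irreducible representations over $\Qq$. For a regular $t\in\mathcal X$ we have $\widetilde V^{\Gamma_t}\neq\widetilde V^\Gamma$, so $W^{\Gamma_t}\neq0$ for some non-trivial summand $W$. Moreover $q_t\leq Q$ by lemma \ref{lem:eisenstein}. We deduce, for every $j\geq0$:
\smallskip

\noindent
$(\ast)$ {\it a closed interval of length $2^j/21$ contains at most $N_0$ elements $t\in\mathcal X$ with $\delta(t)\geq4^j$.}
\smallskip

\noindent
Indeed, take one of these elements as $t_0$, apply proposition \ref{prop:short} with $R=4^j$ to each non-trivial summand, and add up.

Define $k\geq0$ by $2^k\leq\sqrt{B/b}<2^{k+1}$. We split $\mathcal X$ according to the size of $\delta(t)$, recalling that $|\Sigma|\leq b$.
\begin{enumerate}
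\item There are at most $2b\leq2\sqrt{bB}$ integers with $\delta(t)<1$. They include the non-regular ones.
\item Let $0\leq j<k$. The integers with $4^j\leq\delta(t)<4^{j+1}$ lie in at most $b$ intervals of length $8\cdot4^j$, hence in at most $168\,b\,2^j$ intervals of length $2^j/21$. By $(\ast)$, these values of $j$ together contribute at most $168\,b\,2^kN_0\leq168\,N_0\sqrt{bB}$ elements.
\item The interval $[-B,B]$ is covered by at most $42B/2^k+1\leq85\sqrt{bB}$ intervals of length $2^k/21$. By $(\ast)$, at most $85\,N_0\sqrt{bB}$ elements of $\mathcal X$ have $\delta(t)\geq4^k$.
\end{enumerate}
The sum of the three contributions is at most $255\,N_0\sqrt{bB}$. \qed

\subsection{A version without $\log B$}

For very large $B$ one can combine theorem \ref{th:count} with the following result of Paredes and Sasyk \cite[theorem 1.2]{PS}. If $F\in\Zz[T,Y]$ is irreducible, of degrees $d_T$ in $T$ and $d_Y$ in $Y$, then the number of integers $t\in[-B,B]$ such that $F(t,Y)$ has a root in $\Zz$ is
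\begin{equation} \label{eq:PS}
\ll d_Y^{12}\,d_T^5\,(1+\log H(F))^6\,B^{1/d_Y}.
\end{equation}

\begin{corollary} \label{cor:nolog}
For $K=\Qq$ and $P$ as in theorem \ref{th:count}, the number of bad integers in $[-B,B]$ is $\ll m^5n^{12}\log^6(mnH)\,B^{1/2}$.
\end{corollary}

\begin{proof}
There are at most $2mn$ non-regular integers, and we discard them. Let $y_1,\ldots,y_n$ be the roots of $P$ and $z_i=a_0y_i$. Cauchy's bound for roots gives $|z_i|\leq2(m+1)H\max(1,|T|)^m$ on all branches.

Let $S$ be a non-empty proper subset of $\{1,\ldots,n\}$ and $\omega$ the size of its orbit under $G$, so that $2\leq\omega\leq2^n$. Choose an integer $k\in[0,n\omega]$ such that $\zeta_S=\prod_{i\in S}(k-z_i)$ differs from the corresponding product over every other set in the orbit. The minimal polynomial $F_S\in\Zz[T,Y]$ of $\zeta_S$ is monic of degree $\omega$ in $Y$. The bound on the $z_i$, at infinity and on the unit circle, gives $\deg_TF_S\leq\omega mn$ and $\log H(F_S)\ll\omega n\log(\omega mnH)$. If $t$ is regular and bad, then $G_t$ stabilizes some $S$, and $F_S(t,Y)$ has the root $\zeta_S(t)\in\Zz$.

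If $\omega=2$, then $S$ and its complement are the orbits of a subgroup of index $2$, and the corresponding character of $G$ occurs in the permutation representation $\Qq^n$. So there are at most $2n$ such sets. By (\ref{eq:PS}) they account for $\ll m^5n^{12}\log^6(mnH)B^{1/2}$ integers.

By (\ref{eq:PS}) again, the sets with $\omega\geq3$ account for at most $AB^{1/3}$ integers, where $A=(2^nm\log(mnH))^\gamma$ for an absolute constant $\gamma$. This proves the corollary when $B\geq A^6$. When $B<A^6$ we have $\log B\ll n\log(mnH)$, and theorem \ref{th:count} gives the result.
\end{proof}

\section{Proof of theorem \ref{th:several}} \label{sec:several}

We reduce to theorem \ref{th:count} by restricting to lines, first in the variables $\underline Y$ and then in the parameters $\underline T$.

\subsection{Stage 1: from $s$ variables to one}

Let $n=\deg_{\underline Y}F$ and let $F_n$ be the part of $F$ that is homogeneous of degree $n$ in $\underline Y$. Choose $c_2,\ldots,c_s\in\{0,\ldots,d\}$ with $F_n(\underline T,1,c_2,\ldots,c_s)\neq0$. With new indeterminates $\underline U=(U_2,\ldots,U_s)$, set
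$$P(\underline T,\underline U,Y)=F(\underline T,\,Y,\,U_2+c_2Y,\ldots,U_s+c_sY).$$
This linear change of variables is invertible. So $P$ is irreducible over $K$, of total degree $d$ and of degree $n$ in $Y$. Also $\log H(P)\ll\log H(F)+d\log(\nu d)$.

Suppose that $P(\underline t,\underline u,Y)$ is irreducible of degree $n$ for some $\underline u$. In any factorization of $F(\underline t,\underline Y)$ the degrees of the factors add up to $n$, so none of them drops on the line defined by $\underline u$. Hence $F(\underline t,\underline Y)$ is irreducible. Theorem \ref{th:several} thus follows from the next statement, applied with the $\nu-1$ parameters $(\underline T,\underline U)$.

\begin{proposition} \label{prop:param}
Let $P\in\OK[T_1,\ldots,T_r,Y]$ be irreducible over $K$, of total degree $d\geq2$ and of degree $n\geq1$ in $Y$. The proportion of $\underline t\in\{1,\ldots,B\}^r$ such that $P(\underline t,Y)$ is not irreducible of degree $n$ in $K[Y]$ is
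$$\ll\kappa^{5/2}\,r\,d^6\,\big(\log H(P)+d\log(rdB)\big)\,B^{-1/2}.$$
\end{proposition}

\subsection{Stage 2: from $r$ parameters to one}

We will use the Zippel--Schwartz lemma: a non-zero polynomial of degree $\leq k$ has at most $kB^{r-1}$ zeros in $\{1,\ldots,B\}^r$. It settles the case $n=1$ of proposition \ref{prop:param}, so we assume $n\geq2$.

\subsubsection{A preliminary lemma}
Ruppert \cite{Ru} proved the following effective form of Noether's theorem. For each $k\geq2$ there are integral forms of degree $k^2-1$ in the coefficients of a polynomial $g(T,Y)$ of degree $\leq k$ which, over an algebraically closed field of characteristic $0$, all vanish if and only if $g$ is reducible or has degree $<k$. From it we derive an effective Bertini statement of a standard kind.

\begin{lemma} \label{lem:lines}
Let $\underline\alpha,\underline\beta$ be $r$-tuples of indeterminates. There is a non-zero $\Phi\in\Qb[\underline\alpha,\underline\beta]$ of degree $\leq2d^3$ such that, for $\underline a,\underline b\in\Zz^r$ with $\Phi(\underline a,\underline b)\neq0$, the polynomial $P(\underline b+T\underline a,Y)$ is irreducible of degree $n$ in $K(T)[Y]$.
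\end{lemma}

\begin{proof}
Up to a constant, $P$ is a product of irreducible polynomials $P_i\in\Qb[\underline T,Y]$ that are permuted transitively by $\Gal(\Qb/K)$. Set $\Omega_0=\overline{\Qq(\underline\beta)}$ and $\Omega=\overline{\Omega_0(\underline\alpha)}$. We first check that $g=P_1(\underline\beta+T\underline\alpha,Y)$ is irreducible in $\Omega[T,Y]$.

The coefficients of $P_1$ relative to $Y$ are coprime. Their common zero set is therefore empty or of codimension $\geq2$, and the generic line misses it. So $g$ has no non-constant factor in $\Omega[T]$.

The polynomial $P_1(\underline\beta+\underline X,Y)$ is irreducible in $\Omega_0(\underline X)[Y]$. At $\underline X=0$ it keeps its degree and has simple roots, so its roots lie in $\Omega_0[[\underline X]]$. Let $z_j(\underline X)$ be their products with the leading coefficient; these series are integral over $\Omega_0[\underline X]$. If $g$ were reducible in $\Omega(T)[Y]$, the elementary symmetric functions of a non-empty proper subset of the $z_j(T\underline\alpha)$ would lie in $\Omega(T)$, hence in $\Omega[T]$ by integrality. Now for $h\in\Omega_0[[\underline X]]$, the coefficient of $T^k$ in $h(T\underline\alpha)$ is the homogeneous part of degree $k$ of $h$, evaluated at $\underline\alpha$. So the same symmetric functions of the $z_j(\underline X)$ would be polynomials, and $P_1(\underline\beta+\underline X,Y)$ would be reducible. This proves that $g$ is irreducible.

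Let $\Phi_0\in\Qb[\underline\alpha,\underline\beta]$ be a non-zero value at $g$ of one of Ruppert's forms for $k=\deg g$, or $\Phi_0=1$ if $\deg g=1$. Let $a_0$ and $\Delta$ be the leading coefficient and the discriminant of $P$ relative to $Y$, and set $\Phi=\Phi_0\,a_0(\underline\beta)\,\Delta(\underline\beta)$. Then $\deg\Phi\leq d(d^2-1)+d(2d-1)\leq2d^3$.

If $\Phi(\underline a,\underline b)\neq0$, then $P(\underline b+T\underline a,Y)$ is separable of degree $n$ in $Y$. Its factors $P_i(\underline b+T\underline a,Y)$ are irreducible over $\Qb$, involve $Y$, are pairwise non-proportional by separability, and are conjugate over $K$. Their product is therefore irreducible in $K(T)[Y]$.
\end{proof}

\subsubsection{Proof of proposition \ref{prop:param}}

Fix $\underline a\in\{1,\ldots,3d^3\}^r$ such that the polynomial $\Phi(\underline a,\underline\beta)$ is non-zero. It has at most $2d^3B^{r-1}$ zeros in the box $\mathcal B=\{1,\ldots,B\}^r$.

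Partition $\mathcal B$ into classes modulo $\Zz\underline a$. Each class contains a point $\underline b$ with $\underline b-\underline a\notin\mathcal B$, that is, with $b_i\leq a_i$ for some $i$. So there are at most $3rd^3B^{r-1}$ classes.

Consider a class containing a point $\underline b$ with $\Phi(\underline a,\underline b)\neq0$. Its elements have the form $\underline b+t\underline a$ with $t\in\Zz$ and $|t|\leq B$. By lemma \ref{lem:lines}, theorem \ref{th:count} applies to $P(\underline b+T\underline a,Y)$ with $m=d$. As $P$ has at most $(r+2)^d$ monomials, this polynomial has height at most $H(P)(r+2)^d(B+3d^3)^d$. So the number of points $\underline t$ of the class for which $P(\underline t,Y)$ is not irreducible of degree $n$ is
$$\ll\kappa^{5/2}\,d^3\,\big(\log H(P)+d\log(rdB)\big)\,B^{1/2}.$$
The remaining classes contain at most $2d^3B^{r-1}$ points in all. Adding up and dividing by $B^r$ proves the proposition, and with it theorem \ref{th:several}. \qed

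\end{document}
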